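\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\ii}{\mathrm{i}}
\numberwithin{equation}{section}

\begin{document}
\title[Smooth laws of LQG distances]{Smooth laws of distances in Liouville
quantum gravity with applications to the geodesic two-point function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The geodesic two-point function of two-dimensional quantum gravity is the
density of the distance between two random points of a random sphere of unit
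area. It is known explicitly for pure gravity. For gravity coupled to matter,
its behaviour is the subject of a scaling hypothesis from 1995. We prove for
every $\gamma\in(0,2)$ that the two-point function of the $\gamma$-Liouville
quantum gravity sphere is smooth and strictly positive on $(0,\infty)$ and
decays rapidly at infinity. At short distances it is a constant multiple of
$r^{d_\gamma-1}(1+O(r^\delta))$, where $d_\gamma$ is the Hausdorff dimension,
and this expansion may be differentiated arbitrarily often. We also obtain a
smooth density for the distance from the origin to a fixed point in the
whole-plane model. The proof uses confluence of geodesics to extract from many
annuli absolutely continuous contributions which enter the distance additively.
\end{abstract}
\maketitle

\section{Introduction}

Let $\sR$ be the distance between two points sampled independently from the
area measure of the unit-area $\gamma$-Liouville quantum gravity (LQG) sphere,
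where $\gamma\in(0,2)$. This article is concerned with the question whether
there is a smooth function $G$ such that
\begin{equation}\label{question}
\PP(\sR\in dr)=G(r)\,dr,\qquad
G(r)\sim \mathrm{const}\cdot r^{d_\gamma-1}\quad\text{as }r\to0 .
\end{equation}
Here $d_\gamma$ is the Hausdorff dimension of the LQG metric. The function $G$
is called the \emph{geodesic two-point function}. On a surface of area $v$, the
mean size of a geodesic sphere of radius $r$ is
$v^{1-1/d_\gamma}G(rv^{-1/d_\gamma})$.

Ambj{\o}rn and Watabiki \cite{AW} proposed the two-point function as the basic
observable of two-dimensional quantum gravity and computed it for pure gravity;
see \cite{BDG} for a combinatorial derivation. Pure gravity is the case
$\gamma=\sqrt{8/3}$, where the LQG sphere is the Brownian map \cite{MS}. For
gravity coupled to matter, that is for the other values of $\gamma$, no formula
is available. A scaling function with the behaviour \eqref{question} was
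postulated and tested numerically in \cite{AJW} and \cite{CTBJ}, and this
hypothesis underlies many numerical measurements of $d_\gamma$. We refer to
\cite{AB} for a survey.

The construction of the LQG metric in \cite{DDDF} and \cite{GMuniq} made
\eqref{question} a mathematical question. Moments of distances were estimated
in \cite{DFGPS}. Balls of radius $r$ have area $r^{d_\gamma+o(1)}$ by
\cite{AFS}, and the area measure is a Minkowski content by \cite{GS}. These
statements are integrated in $r$ and do not control a density. The closest work
we know of is the recent article of Cai \cite{Cai}, who obtains absolute
continuity of joint laws of distance ratios for the whole-plane field from a
first order calculus. For $\gamma\neq\sqrt{8/3}$ we are not aware of an earlier
proof that $G$ is continuous, or of pointwise asymptotics for it.

We answer the question affirmatively for all $\gamma\in(0,2)$. The function $G$
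is $C^\infty$ on $(0,\infty)$ and decays faster than any power, together with
its derivatives (Theorem \ref{smooth}). It satisfies \eqref{question} with a
polynomial error term, also after differentiation (Theorem \ref{short}), and it
has no zeros (Theorem \ref{positive}). We do not find a formula for $G$, and we
do not treat joint laws of several distances.

The difficulty is that a distance is an infimum over paths. When the field is
varied, geodesics can switch at every scale, so the repeated integration by
parts of Malliavin calculus is not at our disposal. We use the following
observations instead.
\begin{itemize}
\item The geodesics from a point cross a suitable annulus along finitely many
arcs. If all these arcs are lengthened by the same amount $s$, the distance to
every far away point increases by exactly $s$.
\item Hence one annulus contributes a factor to the characteristic function of
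the distance, and this factor tends to $0$ at high frequency. No rate is
needed: at frequency $\lambda$, a number of annuli of order $\log\lambda$
contribute, and the product is smaller than any power of $\lambda$.
\item The normalisation of the area couples all annuli. It can be expanded,
however, so that apart from a negligible remainder each term leaves one long
stretch of annuli undisturbed.
\end{itemize}

The first observation rests on confluence of geodesics, due to Gwynne and
Miller \cite{GMconf}, which we use in the strong form proved in the preprint
\cite{BK} of Bhatia and Kavvadias. Perturbations by bump functions and
independence across scales are standard tools from \cite{GMloc} and
\cite{GMuniq}, and disintegration along finite dimensional families of
perturbations is the stratification method of \cite{DLS}. The device of
splitting an expectation so that a smoothing estimate can be applied on one
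undisturbed stretch is used for jump-diffusions in \cite[Section 7]{FLT}.

Section 2 fixes the setting and lists the results we quote. Section 3 treats
one annulus and Section 4 many annuli. In Section 5 we include the area, and in
Section 6 we deduce smoothness of the densities. Section 7 contains the
short-distance asymptotics and positivity. Section 8, an Appendix, proves the
moment and tail estimates.

\section{Setting and known results}

We fix $\gamma\in(0,2)$, write $d=d_\gamma$, recall that $d>2$, and put
\[
Q=\frac2\gamma+\frac\gamma2,\qquad \xi=\frac\gamma d,\qquad
p=\frac{2(Q-\gamma)}{\gamma}=\frac4{\gamma^2}-1,\qquad \beta=p-1 .
\]
Open discs and annuli are denoted by $B_r(z)$ and $\A_{r,s}(z)$, and the centre
is omitted if it is $0$. A \emph{dyadic} number is an integer power of $2$. A
\emph{circuit} in an annulus is a closed path in it which separates the two
boundary circles. Positive constants $c,C$ may change from line to line.

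Let $|w|_+=\max(|w|,1)$ and let $h$ be the whole-plane Gaussian free field
(GFF) with covariance $\log(|z|_+|w|_+/|z-w|)$. Its average over
$\partial B_r(z)$ is $h_r(z)$, so $h_1(0)=0$. The field
$h^{z,r}=h(z+r\,\cdot)-h_r(z)$ has the law of $h$.

We consider fields $\Psi$ obtained by adding to $h$ a continuous function and
finitely many terms $-\alpha\log|\cdot-z|$ with $\alpha<Q$. Their area measure
is $\mu_\Psi$ and their metric is $D_\Psi$. We write $D_\Psi(\cdot,\cdot\,;O)$
for distances along paths in $O$. Further,
\[
\mathsf c(\Psi)=D_\Psi(\partial B_1,\partial B_2),\qquad
\mathsf m(\Psi)=\mu_\Psi(\A_{1,2}),
\]
and $\mathsf o(\Psi)$ is the infimum of the lengths of circuits in $\A_{1,2}$.
Besides the Markov property of the GFF and the Cameron--Martin theorem we use
the following facts.

\begin{enumerate}
\item[(F1)] (\cite{GMuniq}, \cite{DFGPS}.) $D_\Psi$ is a length metric inducing
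the Euclidean topology, and it is geodesic for $\Psi=h-\alpha\log|\cdot|$.
Lengths and areas in an open set $O$ are determined by $\Psi|_O$. Almost
surely, for all continuous $f$, adding $f$ to $\Psi$ multiplies the length
element by $e^{\xi f}$ and the area element by $e^{\gamma f}$. Lengths and
areas for $\Psi$ are $r^{\xi Q}$ and $r^{\gamma Q}$ times the corresponding
ones for $\Psi(z+r\,\cdot)$.

\item[(F2)] (\cite[Section 1.3]{DFGPS}, \cite{RV}.) If $K_1,K_2$ are disjoint
connected compact sets, not points, in a connected open set $O$, then
$D_h(K_1,K_2;O)$ has moments of all real orders. Joining finitely many such
crossings shows that $\mathsf o(h)$ has all positive moments. For $O$ bounded,
open and nonempty, $\mu_h(O)$ has moments of all orders in $(-\infty,p+1)$.

\item[(F3)] (\cite[Lemma 3.1]{GMloc}, applied to residue classes of $k$.) For
all $a,b>0$ there are $\varepsilon,C>0$ such that, if a property of
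$h|_{\A_{1/2,4}}$ has probability at least $1-\varepsilon$, then for all
$z,r,n$
\[
\PP\big(\text{it fails for $h^{z,2^kr}$ for more than $bn$ indices
$0\le k<n$}\big)\le Ce^{-an}.
\]

\item[(F4)] (Strong confluence, \cite[Theorem 2]{BK}.) Almost surely, whenever
$D_h$-geodesics $P_k$ converge to a $D_h$-geodesic $P$ in the Hausdorff sense
and $\varepsilon>0$, the symmetric difference of $P_k$ and $P$ lies, for large
$k$, in the $D_h$-balls of radius $\varepsilon$ around the endpoints of $P$.
\end{enumerate}

We need (F4) in a local form. Let $g=h-\alpha\log|\cdot|$ with $\alpha<Q$. A
path in an open set $O\subset\C\setminus\{0\}$ is called \emph{$O$-minimal} if
it is parametrised by $D_g$-length and no path in $O$ with the same endpoints
is shorter.

\begin{lemma}\label{confluence}
Almost surely the following holds for all $O$.
\begin{enumerate}
\item[(a)] If $O$-minimal paths $P_k:[a,b]\to O$ converge uniformly to an
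$O$-minimal path $P$, and $\varepsilon>0$, then
$P([a+\varepsilon,b-\varepsilon])\subset P_k([a,b])$ for large $k$.
\item[(b)] No nonconstant $O$-minimal path lies in a circle $\partial B_r$ with
dyadic $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
On each annulus $\A_{1/n,n}$ the difference $g-h$ agrees with a
Cameron--Martin function, so we may assume $\alpha=0$. Pieces of $O$-minimal
paths which are shorter than their distance to $\partial O$ are geodesics.
Hence (a) follows from (F4), applied to finitely many overlapping pieces.

With positive probability some circuit in $\A_{2,4}$ is shorter than
$\mathsf c(h)$, as one sees by subtracting a large bump function supported in
$\A_{2,4}$. For fixed $w$, by tail triviality, this happens almost surely for
$h^{w,r}$ with arbitrarily small $r$. Then $w$ is not an interior point of any
geodesic. We obtain (b) by letting $w$ run through a countable dense subset of
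the circles.
\end{proof}

To describe the sphere we set
\begin{equation}\label{field}
\begin{gathered}
\Phi(w)=h(w)-\gamma\log|w^2-\tfrac14|+(3\gamma-2Q)\log|w|_+,\\
V=\mu_\Phi(\C),\qquad \rho=D_\Phi(-\tfrac12,\tfrac12),\qquad R=\rho V^{-1/d}.
\end{gathered}
\end{equation}
The area $V$ has moments of all orders in $(-\infty,p)$. Under the law weighted
by $V^\beta$, the field $\Phi-\gamma^{-1}\log V$ with the marked points
$\pm\frac12,\infty$ is the unit-area sphere of \cite{DKRV}. By \cite[Theorem
1.1 and Section 2.2]{AHS} it coincides with the unit-area sphere of \cite{DMS},
marked by three independent samples from its area measure. Therefore
\begin{equation}\label{law}
\E[F(\sR)]=\E[V^\beta F(R)]\,/\,\E[V^\beta]
\end{equation}
for bounded measurable $F$.

For $z=\pm\frac12$ and $r\le\frac18$, the natural unit of $D_\Phi$-length on
$\partial B_r(z)$ is $\ell_z(r)=r^{\xi(Q-\gamma)}e^{\xi h_r(z)}$, and the unit
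of area is $\ell_z(r)^d$. Since $h_r(z)$ has variance $\log(1/r)$,
\begin{equation}\label{ellmoment}
\E[\ell_z(r)^{d\theta}]=r^{\gamma^2\theta(p-\theta)/2}.
\end{equation}
By (F1) we have for $r\le\frac1{16}$, up to deterministic constant factors,
\begin{equation}\label{units}
\begin{gathered}
\mu_\Phi(\A_{r,2r}(z))\asymp\ell_z(r)^d\,\mathsf m(h^{z,r}),\\
D_\Phi(\partial B_r(z),\partial B_{2r}(z))\asymp\ell_z(r)\,\mathsf c(h^{z,r}).
\end{gathered}
\end{equation}
Let $\ell^*$ be the maximum of $\ell_z(r)$ over $z=\pm\frac12$ and dyadic
$r\le\frac1{16}$. Let
$\rho_0=\sum_{z=\pm1/2}D_\Phi(z,\partial B_{1/4}(z))$, so that $\rho_0\le\rho$.
The next lemma is proved in the Appendix.

\begin{lemma}\label{moments}
\begin{enumerate}
\item[(a)] $\rho_0$ has all negative moments, and
$D_\Phi(-\frac12,\frac12;B_1)$ has a moment of some positive order.
\item[(b)] $\rho/\ell^*$ and $R$ have all positive moments.
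\item[(c)] There is $q>p$ such that
$\E[\mu_\Phi(B_T)^q\rho_0^{-d(q-\beta)}]\le CT^C$ for $T\ge2$.
\item[(d)] If $r_{j+1}\ge4r_j$ for all $j$, then
$\E\prod_{j=1}^m\mathsf m(h^{z,r_j})\le C_m$.
\end{enumerate}
\end{lemma}

\section{Absolute continuity on one annulus}

In this section $\alpha<Q$, $D=D_{h-\alpha\log|\cdot|}$, and $K\ge4$ is dyadic.
Let $\tau=D(0,\partial B_K)$, and let $\Omega$ be the unbounded component of
$\{D(0,\cdot)>\tau\}$. It contains $\C\setminus\overline B_K$. We consider the
event
\[
\sU=\{\text{some circuit $\Gamma$ in $\A_{2,K}$ has length less than }
D(\Gamma,\partial B_K)\}.
\]
Let $\cG$ be the $\sigma$-algebra generated by $\sU$ and by the data
\begin{equation}\label{data}
h|_{B_2},\qquad (h_r(0))_{r\text{ dyadic}},\qquad (\Omega,h|_\Omega).
\end{equation}
The last item means that, for every finite union $O$ of rational discs, we
record whether $\overline O\subset\Omega$ and, if so, $h|_O$. Let $\kappa$ be
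the conditional law of $\tau$ given $\cG$, and put
\[
\widehat\kappa(x)=\int e^{\ii xt}\kappa(dt),\qquad
\omega(n)=\sup_{|x|\ge n}|\widehat\kappa(x)| .
\]

\begin{proposition}\label{oneannulus}
The kernel $\kappa$ is determined by $h|_{B_{2K}}$. There are random variables
$\Theta_n$, determined by $h|_{\A_{1/2,2}}$, such that almost surely
\[
\E\big[\omega(n)\one_\sU\,\big|\,h|_{B_2}\big]\le\Theta_n
\qquad\text{and}\qquad \Theta_n\to0 .
\]
\end{proposition}

The point is that the bound does not depend on the field near the origin. We
condition on $h|_{\A_{1/2,2}}$. Then $\iota=h|_{B_2}$ and
$H=h|_{\C\setminus\overline B_{1/2}}$ are independent, and $H$ is a fixed
distribution plus a zero-boundary GFF on $\C\setminus\overline B_2$. We write
$h=(\iota,H)$ and note that $\sU$ depends only on $H$. We call $\iota$
\emph{typical} if, for almost every $H$, the field $(\iota,H)$ has the almost
sure properties in (F1) and Lemma \ref{confluence}. By Fubini's theorem almost
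every $\iota$ is typical.

We also fix a countable family of smooth bump functions with values in $[0,1]$.
For any point and any neighbourhood of it, the family shall contain a function
supported in the neighbourhood and equal to $1$ near the point.

\begin{lemma}\label{gates}
Every sequence of typical fields has a subsequence $(\iota_n)$ with the
following property. For almost every $H\in\sU$ there are
\begin{itemize}
\item bump functions $\varphi_1,\dots,\varphi_m$ with disjoint supports in
$\A_{2,K}$, which avoid all circles $\partial B_r$ with dyadic $r$,
\item numbers $\eta>0$ and $n_0$, and increasing bi-Lipschitz functions
$L_1,\dots,L_m$ on $[-\eta,\eta]$,
\end{itemize}
such that the following holds. Let $n\ge n_0$ and $t,t'\in[-\eta,\eta]^m$, and
suppose that $L_j(t_j')-L_j(t_j)=s$ for all $j$. Then passing from
$(\iota_n,H+t\cdot\varphi)$ to $(\iota_n,H+t'\cdot\varphi)$ increases $\tau$ by
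$s$ and leaves the data \eqref{data} unchanged.
\end{lemma}

\begin{proof}
\emph{Step 1: the subsequence.} Let $D_n$ be the metric belonging to
$(\iota_n,H)$, and let $c_n=D_n(0,\partial B_1)$. Lengths in
$\{|w|>\frac12\}$ do not depend on $n$. The functions
\[
a_n(u)=D_n(0,u;B_2)-c_n,\qquad b_n(u,v)=D_n(u,v;B_2)
\qquad(u,v\in\partial B_1)
\]
do not depend on $H$. They vanish somewhere and are $1$-Lipschitz in each
variable for the fixed metric $D(\cdot,\cdot\,;\A_{1/2,2})$. We pass to a
subsequence along which both converge uniformly.

Put $f_n=D_n(0,\cdot)-c_n$ on $\{|w|\ge1\}$, and consider a $D_n$-geodesic from
$0$ to a point of this set. Its length between the first and the last visit to
$\partial B_1$ is at most the diameter of $\partial B_1$ for
$D(\cdot,\cdot\,;\A_{1/2,2})$. So it makes at most $k_0$ excursions from
$\partial B_1$ to $\partial B_2$ and back, with $k_0$ independent of $n$. Remove
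these excursions and the piece after the last visit to $\partial B_1$. At most
$k_0+1$ pieces remain, all in $B_2$. Replacing them by almost optimal paths for
$D_{n'}$, and using symmetry, we get
\[
\|f_n-f_{n'}\|_\infty\le\|a_n-a_{n'}\|_\infty+k_0\|b_n-b_{n'}\|_\infty .
\]
Hence $f_n$ converges uniformly to a function $f$, which is $1$-Lipschitz along
paths in $\{|w|\ge1\}$.

\emph{Step 2: finitely many arcs.} Let $\Gamma$ be as in the definition of
$\sU$, and let $E$ be the unbounded component of $\C\setminus\Gamma$. The
oscillation of $f$ on $\Gamma$ is at most the length of $\Gamma$, while
$\min_{\partial B_K}f\ge\min_\Gamma f+D(\Gamma,\partial B_K)$. So we can choose
\[
\max_\Gamma f<s_0<s_1<s_2<\min_{\partial B_K}f .
\]
Let $\mathcal P$ be the set of paths
$P:[s_0,s_1]\to\overline E\cap\overline B_K$ of speed at most one with
$f(P(s))=s$. It is compact for uniform convergence. Its elements lie in
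$E\cap B_K$ and are $\{|w|>1\}$-minimal. Step 3 will show that it is nonempty.

If $P_k\to P$ in $\mathcal P$, then $P_k=P$ on any given compact subinterval of
$(s_0,s_1)$ for large $k$. This follows from Lemma \ref{confluence}(a), because
$f$ determines the time at which a point is visited. By compactness, the paths
in $\mathcal P$ have only finitely many restrictions to such an interval. Two
of them can meet only at equal times, and these times form a closed set. After
shrinking the interval finitely often, we obtain $[a,b]\subset(s_0,s_1)$ with
$a<b$ on which the distinct restrictions $P_1,\dots,P_m$ are disjoint. Put
$u_j=P_j(a)$, $v_j=P_j(b)$ and $\varepsilon=(b-a)/10$.

By Lemma \ref{confluence}(b) there is
$\sigma_j\in[a+4\varepsilon,b-4\varepsilon]$ such that $P_j(\sigma_j)$ lies on
no dyadic circle. We choose $\varphi_j$ equal to $1$ near this point, with
support in
\[
E\cap B_K\cap\{a+3\varepsilon<f<b-3\varepsilon\},
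\]
and so small that it avoids the dyadic circles, the other arcs and the other
supports. Then we choose $\delta\in(0,\varepsilon)$ and an open neighbourhood
$N_j\subset E\cap B_K$ of the arc $P_j$, disjoint from the other supports, such
that $\varphi_j=1$ on $N_j\cap\{|f-\sigma_j|\le\delta\}$.

Let $L_j(t)$ be the distance from $u_j$ to $v_j$ within $N_j$ after
$t\varphi_j$ has been added to the field. Every path from $u_j$ to $v_j$ in
$N_j$ spends $D$-length at least $2\delta$ in $\{\varphi_j=1\}$. Hence, for
$t<t'$,
\[
L_j(t)+2\delta(e^{\xi t'}-e^{\xi t})\le L_j(t')\le e^{\xi(t'-t)}L_j(t),
\]
and $L_j$ is increasing and bi-Lipschitz on bounded intervals.

\emph{Step 3: stability.} Let $D_n^t$ be the metric belonging to
$(\iota_n,H+t\cdot\varphi)$, and let $f_n^t=D_n^t(0,\cdot)-c_n$. The
perturbation does not affect a path before it reaches $\partial B_1$, so
$e^{-\xi|t|}f_n\le f_n^t\le e^{\xi|t|}f_n$. In particular $f_n^t\to f$ locally
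uniformly as $n\to\infty$ and $t\to0$. Let $E'=E\cap\{f\ge s_2\}$. We claim
that for large $n$ and small $t$ every $D_n^t$-geodesic from $0$ to a point of
$E'$ has the following property: for some $j$ it runs from $u_j$ to $v_j$
within $N_j$, and it avoids all supports before $u_j$ and after $v_j$.

Suppose that there are counterexamples with $n\to\infty$ and $t\to0$.
Parametrise them by length minus $c_n$. Eventually they are defined on
$[s_0,s_1]$, they can meet $\Gamma$ only before time $s_0$, and they can meet
$\partial B_K$ only after time $s_2$. Since they end in $E$, they lie in
$E\cap B_K$ during $[s_0,s_1]$. A subsequence converges uniformly on
$[s_0,s_1]$ to an element of $\mathcal P$, which equals some $P_j$ on $[a,b]$.

Eventually the supports can be met only at times in
$(a+2\varepsilon,b-2\varepsilon)$. Thus the restrictions of the geodesics and
of their limit to $[s_0,a+\varepsilon]$ and to $[b-\varepsilon,s_1]$ are
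$O$-minimal for the unperturbed field, where $O$ is $\{|w|>1\}$ with the
supports removed. By Lemma \ref{confluence}(a) the geodesics eventually contain
$u_j$ and $v_j$. They visit these points at times tending to $a$ and $b$, and
by uniform convergence they stay in $N_j$ in between. This contradiction proves
the claim.

\emph{Step 4: conclusion.} For large $n$, small $t$ and $w\in E'$ we obtain
\[
D_n^t(0,w)=\min_j\big\{D_n^\circ(0,u_j)+L_j(t_j)+D_n^\circ(v_j,w)\big\},
\]
where $D_n^\circ$ is the distance along paths avoiding the supports. Indeed,
``$\ge$'' is the claim, and ``$\le$'' follows by concatenation. As $D_n^\circ$
does not depend on $t$, we have $f_n^{t'}=f_n^t+s$ on $E'$ for $t,t'$ as in the
lemma. Since $\partial B_K\subset E'$, the time $\tau$ increases by $s$.

For large $n$ and small $t$, the set $\Omega$ is the unbounded component of
$\{w\in E:f_n^t(w)>\min_{\partial B_K}f_n^t\}$, and this set is contained in
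$E'$. So it is the same for $t$ and $t'$. The supports avoid $E'$, $B_2$ and
the dyadic circles, hence all the data \eqref{data} are unchanged.
\end{proof}

\begin{proof}[Proof of Proposition \ref{oneannulus}]
The $\sigma$-algebra $\cG$ is generated by $h|_{\C\setminus\overline B_K}$ and
a $\sigma$-algebra $\cG_0$ with
$\sigma(h|_{\A_{K,2K}})\subset\cG_0\subset\sigma(h|_{B_{2K}})$. Given
$h|_{\A_{K,2K}}$, the fields $h|_{B_{2K}}$ and $h|_{\C\setminus\overline B_K}$
are independent. Since $\tau$ is determined by $h|_{B_{2K}}$, the kernel
$\kappa$ is the conditional law of $\tau$ given $\cG_0$. This is the first
assertion.

Choose $\cG$-measurable $x_n,\zeta_n$ with $|x_n|\ge n$, $|\zeta_n|=1$ and
$\zeta_n\widehat\kappa(x_n)\ge\omega(n)/2$. On $\sU$ they agree with Borel
functions of the data \eqref{data}, which we may assume to satisfy
$|x_n|\ge n$ and $|\zeta_n|=1$ everywhere. With these functions put
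$F_n(\iota,H)=\zeta_ne^{\ii x_n\tau}$. Then
\[
\E[\omega(n)\one_\sU\mid\iota]\le
2\big|\E_H[F_n(\iota,H)\one_\sU]\big|,
\]
where $\E_H$ integrates over $H$. Let $\Theta_n$ be the essential supremum of
the right side under the conditional law of $\iota$. If $\Theta_n$ did not tend
to $0$, the right side would stay bounded away from $0$ along a sequence of
typical $\iota_n$. It therefore suffices to show that
$\E_H[F_n(\iota_n,H)\one_\sU]\to0$ along the subsequence of Lemma \ref{gates}.

Take $H,\varphi,\eta,L_j$ as in that lemma, and use the coordinates
$y_j=L_j(t_j)$, which range over a box. On each segment in the direction
$e=(1,\dots,1)$, the function $F_n(\iota_n,H+t\cdot\varphi)$ has the form
$s\mapsto\zeta e^{\ii xs}$ with $|\zeta|=1$ and $|x|\ge n$. Its integral
against an integrable function $\psi$ on the box is thus bounded by
\[
C\int_{e^\perp}\sup_{|x|\ge n}\Big|\int_\R\psi(y+se)e^{\ii xs}ds\Big|\,dy .
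\]
This tends to $0$ by the Riemann--Lebesgue lemma and dominated convergence. The
change of coordinates is bi-Lipschitz, so
\begin{equation}\label{weak}
F_n(\iota_n,H+t\cdot\varphi)\to0\quad\text{weak-$*$ in }
L^\infty([-\eta,\eta]^m,dt).
\end{equation}

For fixed $\varphi$ and rational $\eta>0$, the set of all $H$ satisfying
\eqref{weak} is measurable. Up to a null set, $\sU$ is therefore a countable
disjoint union of measurable sets $\mathsf S$, on each of which \eqref{weak}
holds with one fixed pair $(\varphi,\eta)$. For such a set write
$H=H^\perp+t\cdot\varphi$, where $t$ is a nondegenerate Gaussian vector
independent of $H^\perp$. For fixed $H^\perp$, the set
$\{t:H^\perp+t\cdot\varphi\in\mathsf S\}$ is covered by countably many open
boxes on which $F_n\to0$ weak-$*$. Hence $\E_H[F_n\one_{\mathsf S}\mid
H^\perp]\to0$, and dominated convergence completes the proof.
\end{proof}

\section{Decay of characteristic functions along many annuli}

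Let $\alpha<Q$, $\overline{B_{r_0}(z)}\subset B_1$ and
$z'\notin\overline{B_{r_0}(z)}$. We consider a field
$\Psi=h-\alpha\log|\cdot-z|+f$ of the type described in Section 2, where $f$ is
deterministic, harmonic in $B_{r_0}(z)$, and $f(z)=0$. We put
$\ell(r)=r^{\xi(Q-\alpha)}e^{\xi h_r(z)}$. The field $\Phi$ has this form with
$\alpha=\gamma$, $z=-z'=\pm\frac12$, $r_0=\frac14$ and $\ell=\ell_z$.

\begin{proposition}\label{manyannuli}
For all $M,N,\eta>0$ there is $C$ with the following property. Let
$\lambda\ge2$ and $x\in\R$, and let $r_-,r_+$ be dyadic with
$\lambda^{-M}\le r_-<r_+\le r_0/4$. Let $W$ be a random variable with
$|W|\le1$, determined by
\[
h|_{B_{r_-}(z)},\qquad h|_{\C\setminus\overline{B_{r_+}(z)}},\qquad
(h_r(z))_{r\text{ dyadic}} .
\]
Assume that $W$ vanishes unless
\begin{equation}\label{growth}
\ell(r_+)\ge\lambda^\eta\ell(r_-)\quad\text{and}\quad
|x|\,\ell(r)\ge\lambda^\eta\text{ for all dyadic }r\in[r_-,r_+].
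\end{equation}
Then $\big|\E[We^{\ii xD_\Psi(z,z')}]\big|\le C\lambda^{-N}$.
\end{proposition}

\begin{proof}
We may assume that $\lambda$ is large. We first remove $f$ near $z$. Let $\chi$
be a smooth cutoff supported in $B_{r_0}(z)$ and equal to $1$ on
$B_{r_0/2}(z)$. The law of $h+\chi f$ has a density with respect to the law of
$h$. This density has all moments, and it depends only on the field outside
$\overline{B_{r_0/4}(z)}$, because $\Delta(\chi f)=0$ on $B_{r_0/2}(z)$. Adding
$\chi f$ does not change $\ell(r)$ for $r\le r_0/4$. We truncate the density at
$\lambda$, absorb it into $W$ and increase $N$ by one. In this way we may
assume that $f=0$ on $B_{r_0/2}(z)$.

\emph{Step 1: a product formula.} Let $4K=2^b$, with an integer $b$ to be
chosen, and put $r_j=2^{bj}r_-$ for those $j\geq0$ with $2^br_j\le r_+$. We
attach an index $j$ to the objects of Section 3 formed with the field
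$h^{z,r_j}$. Put
\[
T_j=D_\Psi(z,\partial B_{Kr_j}(z))=\ell(r_j)\tau_j .
\]
The unit circle lies outside $\overline{B_{Kr_j}(z)}$ and $h_1(0)=0$, so
$\cG_j$ determines $h_{r_j}(z)$. Hence $W$ and all $\ell(r_i)$ are
$\cG_j$-measurable, and
\[
X_j:=\E[e^{\ii xT_j}\mid\cG_j]=\widehat\kappa_j(x\ell(r_j)).
\]
By Proposition \ref{oneannulus}, $X_i$ and $T_i$ are $\cG_j$-measurable for
$i<j$. The difference $D_\Psi(z,z')-T_j$ is the distance from $z'$ to the
boundary of $z+r_j\Omega_j$, so it is $\cG_j$-measurable by (F1). With
$W_j=W\prod_{i<j}X_ie^{-\ii xT_i}$, conditioning on $\cG_j$ gives
\[
\E[W_je^{\ii xD_\Psi(z,z')}]=\E[W_{j+1}e^{\ii xD_\Psi(z,z')}].
\]
Consequently
\begin{equation}\label{product}
\big|\E[We^{\ii xD_\Psi(z,z')}]\big|\le\E\Big[|W|\prod_j|X_j|\Big].
\end{equation}
From now on we discard finitely many events of probability
$O(\lambda^{-N})$, and we assume \eqref{growth}.

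\emph{Step 2: many of the events $\sU_j$ occur.} Let $L=\log_2\lambda$,
$n=\log_2(r_+/r_-)\le ML$ and $y_k=\log_2\ell(2^kr_-)$. The increments of
$(y_k)$ are independent Gaussian variables with a fixed law. For a large
constant $C_1$ we may thus assume that
\[
\sum_{k<n}(y_{k+1}-y_k)^2\le C_1L .
\]
Put $\theta=\eta/(4M)$ and $\nu=\eta^2/(16C_1)$. For a fixed integer $m$
consider $v_k=(y_{k+m}-y_k)/m$, $0\le k<n-m$. Since $y_n-y_0\ge\eta L$, for
large $L$ we have $n>m$ and
\[
\sum_kv_k\ge\eta L-2m\sqrt{C_1L}\ge\eta L/2,\qquad \sum_kv_k^2\le C_1L .
\]
The terms $v_k\le\theta$ contribute at most $\eta L/4$ to the first sum. By the
Cauchy--Schwarz inequality, at least $\nu L$ indices satisfy $v_k>\theta$. Note
that $\nu$ does not depend on $m$.

Call $k$ good if $g_k=h^{z,2^kr_-}-\alpha\log|\cdot|$ satisfies
$\mathsf o(g_k)<C_2$ and $\mathsf c(g_k)>1/C_2$. For $C_2$ large we may assume,
by (F3), that at most $\nu L/4$ indices $k<n$ are not good. Now we choose $m$
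with $2^{\theta m}>C_2^2$. For at least $\nu L/2$ indices $k$, both $k$ and
$k+m$ are good and $v_k>\theta$. For such $k$ the $k$-th dyadic annulus
contains a circuit shorter than the distance across the $(k+m)$-th one. If both
annuli lie in $\A_{2r_j,Kr_j}(z)$, then $\sU_j$ occurs.

The number of $k$ for which there is no such $j$ is at most $(m+3)ML/b+b$. We
fix $b$ so large that this is at most $\nu L/4$ for large $L$. Then at least
$4\nu'L$ of the events $\sU_j$ occur, where $\nu'=\nu/(16b)$.

\emph{Step 3: many factors are small.} Choose $\varepsilon\in(0,1)$ with
$2^M\varepsilon^{\nu'}\le2^{-N}$. By Proposition \ref{oneannulus},
$\PP(\Theta_{n_1}\le\varepsilon^2)$ is as close to $1$ as we like if $n_1$ is
large. We fix $n_1$ so that, by (F3), we may assume
$\Theta_{n_1,j}\le\varepsilon^2$ for all but $\nu'L$ indices $j$. The event
\[
\sU_j\cap\{\Theta_{n_1,j}\le\varepsilon^2\}\cap\{\omega_j(n_1)>\varepsilon\}
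\]
has conditional probability at most $\varepsilon$ given $h^{z,r_j}|_{B_2}$, and
this field determines the corresponding events with smaller index. So the
probability that at least $\nu'L$ of these events occur is at most
$2^{ML}\varepsilon^{\nu'L}\le\lambda^{-N}$.

In the remaining case $\omega_j(n_1)\le\varepsilon$ for at least $2\nu'L$
indices. As $|x|\ell(r_j)\ge\lambda^\eta\ge n_1$, the product in
\eqref{product} is then at most $\varepsilon^{2\nu'L}\le\lambda^{-N}$.
\end{proof}

\section{The joint characteristic function of distance and area}

We return to the field $\Phi$. Its area $V$ depends on all annuli, so
$e^{\ii yV}$ cannot serve as the weight $W$ in Proposition \ref{manyannuli}.
However, a region of diameter $\ell$ has area of order $\ell^d$, and $d>2$.
This leaves room for an expansion.

\begin{proposition}\label{joint}
For all $M,N>0$ there is $C$ such that
\[
\big|\E\big[\one_{\{\ell^*\ge\lambda^{-1/2}S\}}\,e^{\ii x\rho+\ii yV}\big]\big|
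\le C\lambda^{-N}
\]
whenever $\lambda\ge2$, $S\ge\lambda^{-M}$, $|x|\ge\lambda^{7/8}S^{-1}$ and
$|y|\le\lambda^{5/4}S^{-d}$.
\end{proposition}

\begin{proof}
We split the event according to whether $\ell_{1/2}$ reaches the level
$\lambda^{-1/2}S$ or only $\ell_{-1/2}$ does. We treat either part, let $z$ be
the corresponding centre, and write $\ell=\ell_z$. Fix an integer $m>4N$ and
put $\eta=1/(48m)$. All radii below are dyadic.

By \eqref{ellmoment} with $\theta=p/2$ and by Gaussian tail bounds, there are
$M'$ and a radius $r_*\in[\lambda^{-M'},2\lambda^{-M'}]$ such that the
following holds outside an event of probability $O(\lambda^{-N})$. We have
$\ell(r)<S/\lambda$ for all $r\le r_*$, and the values of $\ell$ at consecutive
radii in $[r_*,\frac1{16}]$ differ by a factor of at most $\lambda^{\eta/4}$.
We restrict the expectation to this case.

For $1\le j\le m$ let $\Lambda_j=S\lambda^{-13/16+(3j-1)\eta}$. Let $r_j^+$ be
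the smallest radius with $\ell(r_j^+)\ge\Lambda_j$. Let $r_j^-$ be the smallest
radius such that $\ell\ge\lambda^{-3\eta/2}\Lambda_j$ on $[r_j^-,r_j^+]$. Then
$r_*<r_j^-<r_j^+\le\frac1{16}$ and $\ell(r_j^+)\ge\lambda^\eta\ell(r_j^-)$.
Moreover
\begin{equation}\label{bands}
S\lambda^{-13/16}\le\lambda^{-3\eta/2}\Lambda_j\le\ell(r)\le
\lambda^{\eta/4}\Lambda_j\le S\lambda^{-3/4}
\qquad(r_j^-\le r\le r_j^+).
\end{equation}
The ranges of $\ell$ for different $j$ are separated by a factor
$\lambda^{5\eta/4}$, so radii from different intervals differ by a factor of at
least $4$.

The radii $r_j^\pm$ take $O((\log\lambda)^{2m})$ values. We fix these values,
and let $W_0$ be the indicator of this choice and of all the restrictions made
so far. It is determined by the dyadic circle averages around $z$ and by the
field in $B_{1/8}(-z)$. With $V_j=\mu_\Phi(\A_{r_j^-,r_j^+}(z))$ and
$V_J=\sum_{j\in J}V_j$ we have
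\[
e^{\ii yV}=e^{\ii yV}\prod_{j=1}^m\big(1-e^{-\ii yV_j}\big)
-\sum_{\emptyset\ne J\subset\{1,\dots,m\}}(-1)^{|J|}e^{\ii y(V-V_J)} .
\]
If $j\in J$, then $V-V_J$ is determined by the field in $B_{r_j^-}(z)$ and
outside $\overline{B_{r_j^+}(z)}$. By \eqref{bands} we have
$|x|\ell\ge\lambda^{1/16}$ on $[r_j^-,r_j^+]$. So Proposition \ref{manyannuli}
applies with $W=W_0e^{\ii y(V-V_J)}$ and $r_\pm=r_j^\pm$, and each term of the
sum contributes $O(\lambda^{-N-1})$.

For the first term, \eqref{units}, \eqref{bands} and $d>2$ give, when
$W_0\neq0$,
\[
|y|V_j\le C\lambda^{-1/4}\sum_{r_j^-\le r<r_j^+}\mathsf m(h^{z,r}).
\]
By Lemma \ref{moments}(d) this term contributes
$O((\log\lambda)^m\lambda^{-m/4})$. Summing over the values of the radii proves
the proposition.
\end{proof}

\section{Smooth densities in the plane and on the sphere}

\begin{theorem}\label{plane}
Let $\gamma\in(0,2)$ and $z'\neq0$. Then $D_h(0,z')$ has a $C^\infty$ density
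on $\R$, all of whose derivatives are bounded.
\end{theorem}

\begin{proof}
We use Proposition \ref{manyannuli} with $z=0$, $\alpha=0$, $f=0$,
$\lambda=|x|$ and a fixed dyadic $r_+\le r_0/4$. Let $r_-$ be the smallest
dyadic radius such that $\ell\ge\lambda^{-3/4}$ at all dyadic radii in
$[r_-,r_+]$. If $M$ is large, then outside an event of probability
$O(\lambda^{-N})$ we have $\ell(r_+)\ge\lambda^{-1/4}$, $r_-\ge\lambda^{-M}$
and $\ell(r_-)\le\lambda^{-1/2}$. In this case \eqref{growth} holds with
$\eta=\frac14$. Summing over the $O(\log\lambda)$ values of $r_-$, we find that
the characteristic function decays faster than any power.
\end{proof}

\begin{theorem}\label{smooth}
For every $\gamma\in(0,2)$ the law of $\sR$ has a density
$G\in C^\infty(0,\infty)$. For all $k\ge0$ and $\sigma>-d$ there is $C$ such
that
\[
|G^{(k)}(r)|\le C\,r^{-\sigma-1-k}\qquad\text{for all }r>0 .
\]
\end{theorem}

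\begin{proof}
The variable $V^\beta R^\sigma$ lies in $L^{1+\varepsilon}$ for some
$\varepsilon>0$. For $\sigma\ge0$ this follows from $\beta<p$ and Lemma
\ref{moments}(b). For $-d<\sigma<0$ it equals
$V^{\beta-\sigma/d}\rho^\sigma$, and we use $\beta-\sigma/d<p$ and Lemma
\ref{moments}(a). We claim that for $u=\sigma+\ii\lambda$ and every $N$
\begin{equation}\label{mellin}
|\E[V^\beta R^u]|\le C|\lambda|^{-N}.
\end{equation}
By symmetry we may assume that $\lambda$ is large and positive.

Let $\chi\ge0$ be smooth and supported in $(\frac12,2)$, with
$\sum_S\chi(s/S)=1$ for $s>0$, where $S$ runs through the dyadic numbers. Then
\[
\E[V^\beta R^u]=\sum_{S,S'}S^u(S')^{\beta-u/d}\,\E[F(\rho/S,V/S')],\qquad
F(s,t)=\chi(s)s^u\,\chi(t)t^{\beta-u/d}.
\]
Both $\rho$ and $V$ have positive and negative moments of some order. By
H\"older's inequality we can thus choose $M$ such that the terms with $S$ or
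$S'$ outside $[\lambda^{-M},\lambda^M]$ contribute $O(\lambda^{-N})$ in total.
There remain $O(\log^2\lambda)$ terms, with prefactors at most $\lambda^{CM}$.
It suffices to show that for these terms $\E[F(\rho/S,V/S')]$ is
\emph{negligible}, that is, uniformly smaller than any power of $\lambda$.

If $S'<\lambda^{-1/8}S^d$, then $F\ne0$ forces $R\ge c\lambda^{1/(8d)}$, and
Lemma \ref{moments}(b) applies. Let now $S'\ge\lambda^{-1/8}S^d$. By the same
lemma, inserting the indicator of $\{\ell^*\ge\lambda^{-1/2}S\}$ causes a
negligible error. Write
\[
F(s,t)=\iint F_1(a)F_2(b)\,e^{\ii as+\ii bt}\,da\,db,\qquad
\|F_1\|_{L^1}+\|F_2\|_{L^1}\le C\lambda .
\]
The phase $\lambda\log s-as$ has derivative of order $\lambda$ on
$(\frac12,2)$ if $|a|\le\lambda^{7/8}$. The phase $(\lambda/d)\log t+bt$ has
derivative of order $|b|$ if $|b|\ge\lambda^{9/8}$. By repeated integration by
parts, the $L^1$ norms of $F_1$ and $F_2$ on these respective regions are
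negligible. For all other $(a,b)$, Proposition \ref{joint} applies with $x=a/S$
and $y=b/S'$. This proves \eqref{mellin}.

By \eqref{law} and Fourier inversion, $\log\sR$ has a smooth density
$\widetilde G$, and all derivatives of $e^{\sigma s}\widetilde G(s)$ are
bounded. Hence
\begin{equation}\label{logdensity}
|\widetilde G^{(k)}(s)|\le C_{k,\sigma}\,e^{-\sigma s}\qquad(s\in\R,\ \sigma>-d).
\end{equation}
The theorem follows, since $G(r)=\widetilde G(\log r)/r$.
\end{proof}

\section{Applications to the two-point function}

Two marked points are close on the unit-area sphere when almost all the area of
$\Phi$ sits near the third point $\infty$. This area is governed by
\[
I=I(h)=\int_{|w|>1}|w|^{\gamma(\gamma-2Q)}\mu_h(dw).
\]
For $T>1$ put $U_T=T^{-\gamma(Q-\gamma)}e^{\gamma h_T(0)}$. By (F1),
\begin{equation}\label{renewal}
\int_{|w|>T}|w|^{\gamma(\gamma-2Q)}\mu_h(dw)=U_T\,I(h^{0,T}),\qquad
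\E[U_T^q]=T^{\gamma^2q(q-p)/2},
\end{equation}
and $U_T$ is independent of $I(h^{0,T})$. Tail expansions of the following kind
are known from \cite{KRV} and \cite{RVtail}. The Appendix gives a short proof
of the form we need, in the spirit of Goldie's implicit renewal theory
\cite{Gol}.

\begin{lemma}\label{tail}
There are $c_0,\delta_0>0$ such that
$\big|\E[I^\beta;I\ge y]-c_0y^{-1}\big|\le Cy^{-1-\delta_0}$ for all $y>0$.
\end{lemma}

Let $\Phi_\infty=\Phi+2(Q-\gamma)\log|\cdot|_+$ and define
\[
\mathfrak c=c_0\,\E\big[D_{\Phi_\infty}(-\tfrac12,\tfrac12)^{-d}\big]\big/\,
\E[V^\beta].
\]
Since $\Phi_\infty=\Phi$ on $B_1$, Lemma \ref{moments}(a) shows that
$0<\mathfrak c<\infty$.

\begin{theorem}\label{short}
For every $\gamma\in(0,2)$ there is $\delta>0$ such that, for all $k\ge0$,
\[
\partial_r^k\big(G(r)-\mathfrak c\,d\,r^{d-1}\big)=O\big(r^{d-1-k+\delta}\big)
\qquad\text{as }r\to0 .
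\]
\end{theorem}

\begin{proof}
We first prove the integrated statement
\begin{equation}\label{integrated}
\PP(\sR\le r)=\mathfrak c\,r^d+O(r^{d+\delta_1})\quad\text{for some }\delta_1>0 .
\end{equation}
With $x=r^{-d}$ we have to evaluate $\E[V^\beta;V\ge x\rho^d]$ for large $x$.
An error will be called \emph{admissible} if it is $O(x^{-1-c})$ for some
$c>0$. Let $T=x^\varepsilon$ with a small $\varepsilon>0$, and put
$V_T=\mu_\Phi(B_T)$,
\[
\rho^+=D_\Phi(-\tfrac12,\tfrac12;B_{\sqrt T}),\qquad
\rho^-=\min\Big(\rho^+,\sum_{z=\pm1/2}D_\Phi(z,\partial B_{\sqrt T})\Big).
\]
Then $\rho_0\le\rho^-\le\rho\le\rho^+$, and $\rho^\pm$ are determined by
$h|_{B_{\sqrt T}}$.

\emph{Step 1: decoupling.} On $\{|w|>\sqrt T\}$ write $h=h^\circ+\mathfrak h$.
Here $\mathfrak h$ is harmonic, also at $\infty$, and $h^\circ$ is a
zero-boundary GFF independent of $(h|_{B_{\sqrt T}},\mathfrak h)$. Let
$\mathfrak h'$ be an independent copy of $\mathfrak h$, and put
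\[
I'=I\big((h^\circ+\mathfrak h')^{0,T}\big),\qquad V'=U_TI' .
\]
The field $h^\circ-h^\circ_T(0)$ on $\{|w|>T\}$ is independent of
$h_T^\circ(0)$. Hence $I'$ has the law of $I$ and is independent of
$(U_T,\rho^+,\rho^-)$.

By harmonicity, the supremum of $|\mathfrak h-\mathfrak h(\infty)|$ over
$\{|w|\ge T\}$ is at most $CT^{-1/2}$ times its supremum over
$\partial B_{2\sqrt T}$. The latter has Gaussian tails, and its law does not
depend on $T$. Moreover $\Phi-h=(\gamma-2Q)\log|w|+O(T^{-2})$ for $|w|\ge T$.
By \eqref{renewal} we conclude that
\[
V-V_T=V'\,(1+O(T^{-1/4}))
\]
outside an event of probability at most $Ce^{-c\sqrt T}$. By H\"older's
inequality, the integrals of $V^\beta$ and $(V')^\beta$ over this event are
admissible, and we discard it.

\emph{Step 2: the inner area is negligible.} Let $X$ be $V$ or $V'$. On the
event $\{V_T\ge x^{-\varepsilon}V'\}$ we have $X\le Cx^\varepsilon V_T$. With
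$q$ from Lemma \ref{moments}(c) we get on this event
\[
X^\beta\one_{\{X\ge x\rho_0^d/2\}}\le
C\,(x\rho_0^d)^{-(q-\beta)}X^q\le
C\,x^{-(q-\beta)+q\varepsilon}\,V_T^q\rho_0^{-d(q-\beta)} .
\]
Since $q-\beta>1$, the expectation of the right side is admissible for small
$\varepsilon$. Off this event $V/V'=1+O(x^{-\varepsilon/4})$. Up to admissible
errors and factors $1+O(x^{-\varepsilon/4})$, the quantity
$\E[V^\beta;V\ge x\rho^d]$ therefore lies between the two numbers
\[
e_\pm=\E\big[(V')^\beta;\,V'\ge x_\pm(\rho^\pm)^d\big],\qquad
x_\pm=x\,(1\pm Cx^{-\varepsilon/4}).
\]

\emph{Step 3: the main term.} We condition on $(U_T,\rho^\pm)$ and apply Lemma
\ref{tail}. By \eqref{renewal} and Lemma \ref{moments}(a),
\[
e_\pm=c_0\,x_\pm^{-1}\,\E[U_T^p(\rho^\pm)^{-d}]+O(T^Cx^{-1-\delta_0}),
\]
and the error is admissible for small $\varepsilon$. We have $\E[U_T^p]=1$, and
weighting by $U_T^p$ adds $p\gamma\log|\cdot|_+$ to the field on $B_T$. It thus
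replaces $\Phi$ by $\Phi_\infty$.

Outside $B_1$ we have $\Phi_\infty=h-\gamma\log|\cdot|+O(1)$. As $Q>\gamma$,
(F1) and (F2) show that the $\Phi_\infty$-distance across
$\A_{\sqrt T/2,\sqrt T}$ exceeds a positive power of $T$ with probability
$1-O(T^{-c})$. By Lemma \ref{moments}(a) it exceeds
$D_\Phi(-\frac12,\frac12;B_1)$ with probability $1-O(T^{-c})$. In that case the
distances $\rho^\pm$ for $\Phi_\infty$ both equal
$D_{\Phi_\infty}(-\frac12,\frac12)$. All three are always at least $\rho_0$, so
the Cauchy--Schwarz inequality yields
\[
\E[U_T^p(\rho^\pm)^{-d}]=
\E\big[D_{\Phi_\infty}(-\tfrac12,\tfrac12)^{-d}\big]+O(T^{-c}).
\]
This proves \eqref{integrated}.

\emph{Step 4: differentiation.} Put $Z(s)=\PP(\log\sR\le s)-\mathfrak ce^{ds}$.
Let $s\le0$, and let $\|\cdot\|$ be the supremum norm on $[s-1,s]$. By
\eqref{integrated} and \eqref{logdensity} we have, for $k\ge1$,
\[
\|Z\|\le Ce^{(d+\delta_1)s},\qquad \|Z^{(2k)}\|\le C_ke^{(d-\delta_1/2)s}.
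\]
The Landau--Kolmogorov inequality gives
\[
\|Z^{(k)}\|\le C_k\big(\|Z\|+\|Z\|^{1/2}\|Z^{(2k)}\|^{1/2}\big)\le
C_ke^{(d+\delta_1/4)s}.
\]
Since $G(r)-\mathfrak c\,d\,r^{d-1}=Z'(\log r)/r$, the theorem follows with
$\delta=\delta_1/4$.
\end{proof}

\begin{theorem}\label{positive}
For every $\gamma\in(0,2)$ we have $G(r)>0$ for all $r>0$.
\end{theorem}

\begin{proof}
By \eqref{integrated}, $R$ takes arbitrarily small values with positive
probability. We show that it also takes arbitrarily large values, by forcing a
long tube. Let $z=\frac12$ and $r_1=\frac1{16}$. The process
$b(t)=\xi^{-1}\log\big(\ell_z(r_1e^{-t})/\ell_z(r_1)\big)$, $t\ge0$, is a
Brownian motion with drift $-(Q-\gamma)$. By the radial decomposition of the
GFF, it is independent of the field $\Phi'$ obtained by subtracting
$b(\log(r_1/|\cdot-z|))$ from $\Phi$ on $B_{r_1}(z)$.

Let $X_k$ and $Y_k$ be the $\Phi'$-distance across and the $\Phi'$-area of the
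$k$-th dyadic annulus in $B_{r_1}(z)$. Up to bounded factors, the sequences
$X_k/\ell_z(r_1)$ and $Y_k/\ell_z(r_1)^d$ are each identically distributed. The
first is positive and the second is integrable. Let
$c_1=\gamma(Q-\gamma)/2$. By Markov's inequality there is $C$ such that, for
each $n$, with probability at least $\frac12$,
\[
\sum_{k\le n}X_k\ge n/C,\qquad
\mu_{\Phi'}(\C\setminus B_{r_1}(z))+\sum_k2^{-c_1\max(k-n,0)}Y_k\le Cn .
\]
Independently and with positive probability, $|b|\le1$ up to time $n\log2$ and
$b(t)\le2-\frac12(Q-\gamma)(t-n\log2)$ afterwards. If both events occur, then
$R\ge cn^{1-1/d}$.

Now fix $s\in\R$. The law of $h$ is ergodic under translations by a countable
dense subgroup of its Cameron--Martin space, which we may take to consist of
bounded smooth functions. So there is such a function $\varphi$ for which
$\log R(h)<s<\log R(h+\varphi)$ with positive probability. By (F1), the map
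$t\mapsto\log R(h+t\varphi)$ is Lipschitz with constant
$2\xi\|\varphi\|_\infty$. On the event above, the set of $t\in[0,1]$ with
$|\log R(h+t\varphi)-s|\le\varepsilon$ therefore has measure at least
$c\varepsilon$ for small $\varepsilon$. By \eqref{law} and the Cameron--Martin
theorem,
\[
\PP(|\log\sR-s|\le\varepsilon)=
\E\int_0^1 w(h,t)\,\one_{\{|\log R(h+t\varphi)-s|\le\varepsilon\}}\,dt,
\]
where $w(h,t)$ is positive and continuous in $t$. We divide by $\varepsilon$
and apply Fatou's lemma. As $\widetilde G$ is continuous, we obtain
$\widetilde G(s)>0$.
\end{proof}

\begin{remark}
According to the preprint \cite{OAI}, which we have not used, spanning-tree
decorated maps and critical Fortuin--Kasteleyn maps with parameter in $(0,4)$
converge to unit-area LQG spheres in the Gromov--Hausdorff--Prokhorov sense.
Theorems \ref{smooth}--\ref{positive} then describe the limiting distance
profiles of these maps.
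\end{remark}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{moments}]
Sums over $z,r$ run over $z=\pm\frac12$ and dyadic $r\le\frac1{16}$.

(a) The variable $\rho_0$ dominates the distance across a fixed annulus, so it
has all negative moments by (F2). For an upper bound we take circuits in all
annuli $\A_{r,2r}(z)$ and join them by crossings of the annuli $\A_{r,4r}(z)$.
This gives
\begin{equation}\label{chain}
\rho\le D_\Phi(-\tfrac12,\tfrac12;B_1)\le Y+\sum_{z,r}\ell_z(r)Y_{z,r},
\end{equation}
where $Y=D_\Phi(\partial B_{1/16}(-\frac12),\partial B_{1/16}(\frac12);B_1)$.
By (F1) and (F2), $Y$ and the $Y_{z,r}$ have uniformly bounded moments of each
positive order. By \eqref{ellmoment} and the Cauchy--Schwarz inequality, the
part of the sum with $r<2^{-n}$ has a moment of some small fixed order bounded
by $Ce^{-cn}$. This proves (a).

(b) Let $X=\min(\ell^*,V^{1/d})$, which has all negative moments. The part of
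the sum with $r<2^{-n}$ exceeds $X$ with probability at most $Ce^{-cn}$. There
are at most $2n+1$ other terms in \eqref{chain}. After division by $X$ they
have uniformly bounded moments of each positive order, because
$\ell_z(r)\le\ell^*$ and $\ell_z(r)^d\mathsf m(h^{z,r})\le CV$. Taking
$n=\lfloor\sqrt x\rfloor$, we see that $\PP(\rho/X>x)$ decays faster than any
power of $x$.

(c) Fix $q\in(p,p+1)$ and $\theta\in(\max(\beta,0),p)$. Outside the two discs
$B_{1/8}(\pm\frac12)$ the function $\Phi-h$ is bounded above. The area of this
part of $B_T$ is thus at most
$CT^{\gamma Q}e^{\gamma h_T(0)}\mu_{h^{0,T}}(B_1)$, and (F2), (a) and
H\"older's inequality give the required bound for it. Inside the discs we use
\eqref{units}, which implies $\rho_0\ge c\,\ell_z(r)\mathsf c(h^{z,r})$ and
hence
\[
\mu_\Phi(\A_{r,2r}(z))^q\rho_0^{-d(q-\beta)}\le
C\,\ell_z(r)^{d\theta}\,\mathsf m(h^{z,r})^q\,
\mathsf c(h^{z,r})^{-d(q-\theta)}\,\rho_0^{-d(\theta-\beta)} .
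\]
The variable $\ell_z(2r)$ is independent of $h^{z,2r}|_{B_1}$, and this field
determines $\ell_z(r)/\ell_z(2r)$, $\mathsf m(h^{z,r})$ and
$\mathsf c(h^{z,r})$. We split off the power of $\rho_0$ by H\"older's
inequality, with an exponent close to $1$ on the other factors. Then
\eqref{ellmoment} and (F2) bound the expectation by $Cr^c$. We sum over $z,r$
by Minkowski's inequality if $q\ge1$, and by subadditivity otherwise.

(d) The expectation is an integral over $(w_1,\dots,w_m)\in\A_{1,2}^m$. The
integrand is a bounded function times
$\exp\big(\gamma^2\sum_{i<j}C_{ij}\big)$, where
\[
C_{ij}=\operatorname{Cov}\big(h^{z,r_i}(w_i),h^{z,r_j}(w_j)\big)
=-\log\Big|1-\frac{r_iw_i}{r_jw_j}\Big|\le\log2 . \qedhere
\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{tail}]
We have $c\,\mathsf m(h)\le I\le CV$, so $I$ has moments of all orders in
$(-\infty,p)$. In particular the assertion holds for bounded $y$. Let $I_1$ be
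the contribution of $\A_{1,2}$ to $I$. It has moments of all orders below
$p+1$. By \eqref{renewal}, for $0<\operatorname{Re}q<p$,
\[
\big(1-2^{\gamma^2q(q-p)/2}\big)\,\E[I^q]=\E\big[I^q-(I-I_1)^q\big].
\]
With $\theta=\frac12\min(p,1)$ and $\operatorname{Re}q\ge\theta$ we have
\[
|I^q-(I-I_1)^q|\le C(1+|q|)\,I_1^\theta\,I^{\operatorname{Re}q-\theta}.
\]
By H\"older's inequality, the right side of the identity is therefore
holomorphic for $\theta<\operatorname{Re}q<p+\theta/(p+1)$, and it is
$O(1+|q|)$ in closed substrips. It is positive at $q=p$. The factor on the left
tends to $1$ as $|\operatorname{Im}q|\to\infty$, uniformly in the strip. Its
only zero on the line $\operatorname{Re}q=p$ is the simple zero at $p$. So for
some $\delta\in(0,1)$ the function $J(q)=\E[I^q]$ extends meromorphically to
$|\operatorname{Re}q-p|\le\delta$. It is $O(|q|)$ at infinity, and its only
pole is at $p$, with principal part $c_0/(p-q)$, where $c_0>0$.

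Let $\psi$ be a smooth step which rises from $0$ at $1$ to $1$ at
$1+\varepsilon$, with $|\psi^{(k)}|\le C_k\varepsilon^{-k}$. Its Mellin
transform $\widetilde\psi(s)=\int_0^\infty\psi(t)t^{-s-1}dt$ satisfies
$\widetilde\psi(1)=1+O(\varepsilon)$, and
$|\widetilde\psi(s)|\le C\varepsilon^{-2}|s|^{-3}$ for
$|\operatorname{Re}s-1|\le\delta$. Moving the contour to
$\operatorname{Re}s=1+\delta$ gives
\begin{align*}
\E[I^\beta\psi(I/y)]
&=\frac1{2\pi\ii}\int_{\operatorname{Re}s=1-\delta}
\widetilde\psi(s)\,y^{-s}J(\beta+s)\,ds\\
&=c_0\,y^{-1}\big(1+O(\varepsilon)\big)+O\big(\varepsilon^{-2}y^{-1-\delta}\big).
\end{align*}
Finally $\psi(I/y)\le\one_{\{I\ge y\}}\le\psi((1+\varepsilon)I/y)$. The choice
$\varepsilon=y^{-\delta/3}$ proves the lemma with $\delta_0=\delta/3$.
\end{proof}

\end{document}
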